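# The Proper Forcing Axiom Gives a Universal Linear Order of Cardinality ℵ₁

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove from the Proper Forcing Axiom (PFA) that there is a linear order of cardinality $\aleph_1$ into which all linear orders of cardinality $\aleph_1$ embed. The order is defined in ZFC, by lexicographic operations, from a set of $\aleph_1$ reals, a Countryman line and a ladder system. Under PFA it does not depend on these choices, and it can be characterized up to isomorphism. Thus the universality theorems of Baumgartner for sets of reals and of Moore for Aronszajn lines extend to all orders of size $\aleph_1$.

**Key words**: Universal model, Linear order, Proper Forcing Axiom, Countryman line, Measuring

**Subject Classification**: Set Theory, Theory of Orders, Model Theory

## 0. Introduction

**General Description**

Kojman and Shelah [KjSh 409] asked when a theory can have a universal model in a cardinal in which cardinal arithmetic does not provide one. For linear orders and regular $\lambda$ they showed that this is possible only if $\lambda=\mu^+$ and $2^{<\mu}\le\lambda$. The first such cardinal is $\aleph_1$. There Shelah [Sh 100] had forced a universal order together with the failure of CH.

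That result leaves open whether any standard axiom contradicting CH yields a universal order, and what such an order looks like. We answer both questions. Recall that PFA implies $2^{\aleph_0}=\aleph_2$.

**Main Theorem.** *Assume PFA, and let $U$ be the order of cardinality $\aleph_1$ defined in 4.3.*

1. *Every linear order of cardinality $\aleph_1$ embeds into $U$.*
2. *Up to isomorphism, $U$ is the only normal order (see 2.1) of cardinality $\aleph_1$ in which every nonempty open interval is universal.*
3. *Every transitive model of ZFC which computes $\omega_1$ correctly contains a copy of $U$.*

**Background and detailed content**

Martin's Axiom does not suffice for (1). If CH fails and some ladder system on $\omega_1$ guesses clubs, the argument of [KjSh 409] shows that there is no universal order in $\aleph_1$ (see [Dz]). Such a ladder system survives every ccc forcing.

Under PFA, universal objects were known for two main subclasses: the sets of reals of size $\aleph_1$, by Baumgartner [B73], and the Aronszajn lines, by Moore [M09]. Moore [M06] also proved that every uncountable order *contains* one of five basic orders. A general order of size $\aleph_1$ may nest the basic orders to transfinite depth. It may also contain the orders which Baumgartner [B76] built from ladder systems, and analogues of these with uncountably many ladders converging to one ordinal. We use the theorems of [B73] and [M09], and the work of this paper is to control these combinations.

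In Section 1 we study the cut of a point over a countable elementary submodel, and define *local embeddings*. These need not preserve order. In Section 2 we show that a proper forcing turns a local embedding into an embedding, provided the target has enough room. In Section 3 we prove a covering theorem: at all but finitely many members of a fixed club, the cut of a point is described by one of the basic orders. In Section 4 we match the finitely many exceptions with a fixed ladder system, and prove (1). Section 5 contains (2), (3) and two generalizations. The appendix states the results we quote and proves a lemma on clubs.

The use of cuts along a filtration goes back to [B76] and [KjSh 409], and the use of cuts over elementary submodels to [IM] and [M09]. Normality is adapted from the notion for Aronszajn lines in [AS] and [M09]. Forcing with finite chains of models is Todorcevic's method [T84a].

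We do not determine the whole universal spectrum of linear orders. In particular, nothing here settles the case $\mu^+<2^\mu$ with $\mu$ a singular strong limit.

**Notation and Terminology**

An *order* is a linear order belonging to $H(\omega_2)$, and $L^*$ is the reverse of $L$. Products are ordered by first difference. A *monotone map* is a weakly increasing partial function.

A *cut* of $L$ is an initial segment, possibly $\emptyset$ or $L$. A nonempty convex set $K$ has two *ends*: the cut of all points below $K$, and the union of this cut with $K$. A cut *touches* $K$ if it lies weakly between the ends. It *splits* $K$ if it lies strictly between them.

A *model* is a countable elementary submodel $N$ of $H(\omega_2)$ which contains the orders under discussion. Its *height* is $\delta_N=N\cap\omega_1$. We write $N\trianglelefteq N'$ if $N\in N'$ or $N=N'$. A *ladder* to $\delta$ is a cofinal subset of $\delta$ of order type $\omega$.

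## Section 1: Cuts over countable models

This section is in ZFC.

**1.1 Definitions.** Let $x\in L$ and let $N\trianglelefteq N'$ be models.

1. $x\sim_N x'$ means that $x$ and $x'$ belong to the same cuts from $N$. The class of $x$ is $[x]_N$.
2. A cut $I\in N$ is an *upper anchor* of $x$ over $N$ if $x\in I$ and $x$ is strictly above all of $I\cap N$. It is a *lower anchor* if $x\notin I$ and $x$ is strictly below all of $(L\setminus I)\cap N$.
3. The *profile* of $x$ over $(N,N')$ consists of the truth values of three statements:
   - (P1) $[x]_N$ meets $N'$.
   - (P2) Some cut in $N$ is an upper anchor of $x$ over $N'$.
   - (P3) Some cut in $N$ is a lower anchor of $x$ over $N'$.

If $x\in N'$, then (P1) holds while (P2) and (P3) fail. Over $(N,N)$, (P1) says that $x\in N$.

**1.2 Fact.**

(a) Classes are convex, and $[x]_N=\{x\}$ for $x\in N$. If $N\in N'$, then $[x]_N$ belongs to $N'$ iff it meets $N'$. This is the case whenever a cut from $N'$ splits it.

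(b) An upper anchor has cofinality $\omega_1$. If $I\in N$ has cofinality $\omega_1$, then the points with upper anchor $I$ over $N$ form a single class, which is an uncountable final segment of $I$. The symmetric statements hold for lower anchors.

(c) For $x\notin N$, the anchors of $x$ over $N$ are exactly the cuts from $N$ which touch $[x]_N$. There is at most one.

**Proof**: (a) follows by elementarity, since a cut splits at most one class.

For (b), if $I\in N$ has countable cofinality, then $I\cap N$ is cofinal in $I$. Also, every cut from $N$ properly contained in $I$ is bounded by a point of $I\cap N$.

For (c), a cut from $N$ cannot split $[x]_N$, so it touches the class only by being one of its ends. If both ends were in $N$, the class would meet $N$. ⊣

Thus (P1) depends only on $[x]_N$, and (P2), (P3) depend only on $[x]_{N'}$. An anchor over $N'$ which lies in a smaller model is also the anchor over that model.

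**1.3 Lemma.** *Let $f\in N$ be a monotone map from $L$ to $K$, and suppose $f(x)\notin N$.*

(a) *For $x'\in\operatorname{dom}f$ we have $x'\sim_N x$ iff $f(x')\sim_N f(x)$.*

(b) *$x$ and $f(x)$ have the same profile over $(N,N')$ whenever $N\trianglelefteq N'$.*

**Proof**: For a cut $I$ of $L$ let $I^f$ be the cut generated by $f[I]$. For a cut $J$ of $K$ let $J_f$ be the cut generated by $f^{-1}[J]$. Let $a\in\operatorname{dom}f$. Then $a\in J_f$ iff $f(a)\in J$. If $I\in N$ and $f(a)\notin N$, then also $a\in I$ iff $f(a)\in I^f$, because this can fail only when $f(a)=\max f[I]$. These two equivalences give (a).

Consider (P1). If $N'=N$, it fails for both points. If $N\in N'$ and one of the two classes is in $N'$, elementarity and (a) give $x'\in N'$ with $x'\sim_N x$ and $f(x')\sim_N f(x)$.

Consider (P2). Let $I\in N$ be an upper anchor of $x$ over $N'$. Then $f(x)\in I^f$. Suppose $b\in I^f\cap N'$ and $b\ge f(x)$. If $b=\max I^f$, then $b\in N$, so $b>f(x)$. Hence, whether or not $b$ is the maximum, elementarity gives $a\in I\cap N'$ with $f(a)>f(x)$. This contradicts $a<x$. So $I^f$ is an upper anchor of $f(x)$ over $N'$.

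Conversely, let $J\in N$ be an upper anchor of $f(x)$ over $N'$. Then $x\in J_f$. Each point of $J_f\cap N'$ is at most some $a\in N'$ with $f(a)\in J$. Since $f(a)<f(x)$, we have $a<x$. So $J_f$ is an upper anchor of $x$ over $N'$. The case of (P3) is symmetric. ⊣

**1.4 Definitions.** Let $L,U$ be orders and $(x,y)\in L\times U$.

1. The pair is *linked over* $N$ if $N$ contains monotone maps $f,g$, from $L$ and $U$ into one order in $N$, such that $f(x)=g(y)\notin N$.
2. It is *linked below* $N$ if for some $a\in N$ it is linked over every model $M\in N$ with $a\in M$.
3. It is *matched over* $N$ if $x\notin N$, the pair is linked below $N$, and $x,y$ have the same profile over $(N,N')$ whenever $N\trianglelefteq N'$.
4. A function $\varphi:L\to U$ is a *local embedding* if for some $z\in H(\omega_2)$, the pair $(x,\varphi(x))$ is matched over $N$ whenever $z\in N$ and $x\notin N$.

**1.5 Fact.** (a) A pair which is linked over $N$ is matched over $N$. In particular, embeddings are local embeddings.

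(b) If $g\in N$ is monotone and $(x,g(y))$ is matched over $N$, then so is $(x,y)$.

**Proof**: Use 1.3(b) for the profiles. Maps which link a pair over $N$ also link it over every smaller model containing them. For (b), compose the linking map with $g$. ⊣

The next lemma is a relative of the theorem of Gyárfás and Lehel on piercing unions of intervals [GL].

**1.6 Lemma.** *Let $M^*\prec H(\theta)$ be countable, with $\theta$ large. Suppose $M^*$ contains $L$ and a family $\langle K^j_s:s\in\mathcal X,\ j<n\rangle$ of nonempty convex subsets of $L$. Let $t\in\mathcal X$ be such that no cut from $M^*$ touches any $K_t^j$. Then there is $s\in\mathcal X\cap M^*$ with $K_s^j\cap K_t^j=\emptyset$ for all $j<n$.*

**Proof**: The cuts of $L$ form a compact linearly ordered space. Let $Q_s^j$ be the closed interval of cuts touching $K_s^j$. By elementarity, for each finite set $P$ of cuts there is $s$ such that every $Q^j_s$ misses $P$. Take an ultrafilter on $\mathcal X$ such that, for each $P$, almost all $s$ have this property. Let $c_j$ be the limit of $\min Q_s^j$ along it.

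If a closed interval $Q$ misses $c_j$, then for almost all $s$ we have $\min Q_s^j\notin Q$ and $\min Q\notin Q_s^j$. For these $s$ the two intervals are disjoint. So we can choose $s_0,s_1,\dots$ recursively, with $c_j\notin Q^j_{s_m}$, so that for each $j$ the intervals $Q^j_{s_m}$ are pairwise disjoint.

By elementarity, some sequence with this disjointness property belongs to $M^*$. The interval $Q_t^j$ contains no endpoint of its intervals, so it meets $Q^j_{s_m}$ for at most one $m$. Hence some $s_m$ is as required. ⊣

## Section 2: An embedding theorem

**2.1 Definitions.** An uncountable order $U$ is *self-similar* if it embeds into $(a,b)$ whenever $a<b$ in $U$. It is *normal* if:

- (N1) For every cut $I$, either $I$ has cofinality exactly $\omega$, or $U\setminus I$ has coinitiality exactly $\omega$.
- (N2) There is $z\in H(\omega_2)$ such that the following holds whenever $z\in N$ and $y\in U\setminus N$. If $y$ has no upper anchor over $N$, then $[y]_N$ has cofinality $\omega$. If it has no lower anchor, then $[y]_N$ has coinitiality $\omega$.

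By (N1), applied to the trivial cuts, a normal order has cofinality and coinitiality $\omega$. By (N2) and 1.2(b), the classes in (N2) are infinite.

**2.2 Fact.** Let $U$ be normal, and let $N$ contain the parameter of (N2).

(a) If $y<y'$ and $y\not\sim_N y'$, then infinitely many points of $N$ lie between them.

(b) Suppose $N\in N'$ and $y\notin N$. If $y$ satisfies (P1) but not (P2) over $(N,N')$, then infinitely many points of $[y]_N\cap N'$ lie above $y$.

**Proof**: For (a), apply (N1) to a cut from $N$ separating the points. In (b) the class belongs to $N'$, so the claim is clear if it has cofinality $\omega$. Otherwise $y$ has an upper anchor $I$ over $N$. As (P2) fails, some point of $I\cap N'$ is at least $y$, and $I\cap N'$ has no last point. ⊣

**2.3 Theorem** (PFA). *Let $U$ be normal and self-similar. If $L$ has a local embedding into $U$, then $L$ embeds into $U$. If in addition $L$ is normal and self-similar and $U$ has a local embedding into $L$, then $L\cong U$.*

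**Proof**: Let $\varphi:L\to U$ be a local embedding. All models in this proof are assumed to contain the given local embeddings and the parameters from 1.4(4) and (N2).

A condition in $\mathbb P$ is a pair $(h,\mathcal N)$. Here $h$ is a finite strictly increasing partial map from $L$ to $U$, and $\mathcal N$ is a finite $\in$-chain of models. We demand, for $x,x'\in\operatorname{dom}h$ and $N\trianglelefteq N'$ in $\mathcal N$:

1. $x\sim_N x'$ iff $h(x)\sim_N h(x')$.
2. $x$ and $h(x)$ have the same profile over $(N,N')$.
3. If $x\notin N$, then some pair in $[x]_N\times[h(x)]_N$ is linked below $N$.

A stronger condition is larger in both coordinates. By (2), $x\in N$ iff $h(x)\in N$. Any model containing a condition can be added to the top of its chain.

The definition is symmetric in $L$ and $U$. So both parts of the theorem follow from PFA and the next two claims.

**2.4 Claim.** *For each $x\in L$, the conditions with $x\in\operatorname{dom}h$ are dense.*

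**Proof of Claim**: Let $(h,\mathcal N)$ be given, with $x\notin\operatorname{dom}h$. We may assume that $\mathcal N$ is $N_1\in\dots\in N_k$ and that $x\in N_k$. Write $\sim_j$ and $[\ ]_j$ for the relation and the classes over $N_j$.

Let $i$ be the largest index such that $x\sim_i x_1$ for some $x_1\in\operatorname{dom}h$. We define an index $l$ and convex sets $K\ni x$ and $K'\subseteq U$.

- If there is no such index, put $i=l=0$, $K=L$ and $K'=U$.
- If $x$ has no anchor over $N_i$, put $l=i$, $K=[x_1]_i$ and $K'=[h(x_1)]_i$.
- Otherwise assume, by symmetry, that $x$ has an upper anchor $I$ over $N_i$. So does $x_1$, and by (2), $h(x_1)$ has an upper anchor $I'$ over $N_i$. Let $l\ge i$ be largest such that $I$ is an anchor of $x$ over $N_l$. Let $K,K'$ be the $\sim_l$-classes with upper anchors $I,I'$.

In all cases $l<k$. We record three properties.

(a) *$K,K'\in N_{l+1}$.* This is clear if $l=0$ or $l>i$. If $l=i>0$, a cut from $N_{i+1}$ separates $x$ from $x_1$, and so splits $K$. Apply 1.2(a), and then (2) for $x_1$.

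(b) *Let $x_2\in\operatorname{dom}h$ and $y\in K'$. For $1\le j\le l$ we have $x_2\sim_j x$ iff $h(x_2)\sim_j y$. Also, $x_2$ lies below, in or above $K$ exactly when $h(x_2)$ lies below, in or above $K'$.*

For $j\le i$ use (1). If $i<j\le l$, then $x_2\not\sim_j x$. Suppose $h(x_2)\sim_j y$. Then $h(x_2)\sim_i h(x_1)$, and $h(x_2)$ satisfies (P2) over $(N_i,N_j)$. By (1) and (2), $I$ is an anchor of $x_2$ over $N_j$. So $x_2\sim_j x$, a contradiction. The last assertion follows, since for $i>0$ the sets $K,K'$ are final segments of $[x_1]_i$ and $[h(x_1)]_i$.

(c) *If $l>0$, then $x$ satisfies neither (P2) nor (P3) over $(N_l,N_{l+1})$.* This follows from the choice of $l$ and the uniqueness of anchors.

Let $x^-$ and $x^+$ be the nearest points of $K\cap\operatorname{dom}h$ below and above $x$, when they exist. We find $a<b$ in $K'\cap N_{l+1}$ with $h(x^-)<a$ and $b<h(x^+)$, as far as these make sense.

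If both exist, they are inequivalent over $N_{l+1}$, so (1) and 2.2(a) apply. Suppose only $x^-$ exists. If $l=0$, use the fact that $U$ has cofinality $\omega$. If $l>0$, then $x^-$ fails (P2) over $(N_l,N_{l+1})$, because $x$ does. So $h(x^-)$ fails it too, and 2.2(b) applies. The case where only $x^+$ exists is symmetric. If neither exists, use (a) and the fact that $K'$ is infinite.

Choose an embedding $e\in N_{l+1}$ of $U$ into $(a,b)$, and put $y=e(\varphi(x))$. By (b), $h\cup\{(x,y)\}$ is increasing and satisfies (1) for $j\le l$. For $j>l$, the point $x$ is not $\sim_j$-equivalent to any old point. Neither is $y$, because of $a$ and $b$. So (1) holds.

We check (2) over $(N_j,N_m)$, where $j\le m$, and (3) over $N_j$. If $j>l$, then either $x,y\in N_j$, or $(x,y)$ is matched over $N_j$ by 1.5(b) applied to $e^{-1}$. So let $j\le l$.

First consider (P1) and (3). If $j\le i$, they are inherited from $(x_1,h(x_1))$. If $i<j\le l$, then (P1) holds for each of $x,y$ exactly when $m>j$. For (3) in this case, take increasing cofinal $\omega_1$-sequences $s,s'\in N_j$ in $I,I'$. Their inverses link $(s(\delta_{N_j}),s'(\delta_{N_j}))$ over $N_j$.

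Now consider (P2) and (P3).

- If $m\le i$, they are inherited from $(x_1,h(x_1))$.
- If $i<m\le l$, then (P3) fails for both points, while (P2) says that $I\in N_j$ and that $I'\in N_j$, respectively. Both are true for $j\ge i$. For $j<i$ they are equivalent, by (2) for $x_1$ over $(N_j,N_i)$.
- If $m>l$, both statements fail for $x$ by (c). They fail for $y$ because $a<y<b$ and $a,b\in[y]_l\cap N_{l+1}$. ⊣

**2.5 Claim.** *$\mathbb P$ is proper.*

**Proof of Claim**: Let $\theta$ be large. Let $N^*$ be a countable elementary submodel of a still larger $H(\theta')$, containing $\mathbb P$, $H(\theta)$ and our parameters. Put $N=N^*\cap H(\omega_2)$. It suffices to show that every condition with $N$ in its chain is $N^*$-generic. So let $D\in N^*$ be dense and let $q=(h,\mathcal N)\in D$ have $N\in\mathcal N$. We find a member of $D\cap N^*$ compatible with $q$.

*Choosing parameters.* Put $Z=\operatorname{dom}h\setminus N$. For $x\in Z$ choose $(u_x,v_x)\in[x]_N\times[h(x)]_N$ linked below $N$, depending only on $[x]_N$. Choose a finite $F\subseteq N$ containing:

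- (i) $L$, $U$, and those members of $\mathcal N$, $\operatorname{dom}h$ and $\operatorname{ran}h$ which lie in $N$;
- (ii) a cut separating each two $\sim_N$-inequivalent points of $\operatorname{dom}h$, and likewise for $\operatorname{ran}h$;
- (iii) the anchor over $N$ of each $w\in Z\cup h[Z]$ which has one;
- (iv) for each $w\in Z\cup h[Z]$ and $N_0\in\mathcal N\cap N$, a point of $[w]_{N_0}\cap N$ on each side of $w$ on which there is one.

Choose a countable $M^*\prec H(\theta)$ in $N^*$ which contains $\mathbb P$, $D$, $F$, and the witnesses from 1.4(2) for the pairs $(u_x,v_x)$. Put $M=M^*\cap H(\omega_2)$, so $M\in N$. Each pair $(u_x,v_x)$ is linked over $M$, by maps $f_x,g_x$, say. By 1.3, $x$ has an upper (lower) anchor over $M$ iff $h(x)$ does. Enlarge $F$ to a finite $F'\subseteq M$ containing these anchors, the maps $f_x,g_x$, and their target orders.

*Choosing a copy.* Let $t$ be a tuple listing $q$, the models and points of $q$, and the points $u_x,v_x$. Let $\mathcal X$ be the set of tuples which satisfy in $(H(\omega_2),\in,D)$ the same formulas over $F'$ of quantifier rank at most $n$ as $t$ does. Here $n$ is large enough for the finitely many statements transferred below. One formula defines $\mathcal X$, so $\mathcal X\in M^*$.

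Apply 1.6 to the classes $[x]_N$ of those $x\in Z$ which have no anchor over $M$. By 1.2(c), no cut from $M$ touches them. We get a tuple in $\mathcal X\cap M^*$, whose entries we mark with hats, such that

$$(*)\qquad \hat x\not\sim_{\hat N}x\quad\text{for every }x\in Z\text{ with no anchor over }M.$$

Now $\hat q=(\hat h,\hat{\mathcal N})\in D\cap N^*$. The chain $\mathcal N\cup\hat{\mathcal N}$ consists of three consecutive parts:

- the *low* models, which are those in $\mathcal N\cap N$;
- the *new* models, which are the copies of the members of $\mathcal N\setminus N$;
- the *high* models, which are those in $\mathcal N\setminus N$.

Each new model includes $F'$ and belongs to $M$. We show that $(h\cup\hat h,\mathcal N\cup\hat{\mathcal N})$ is a condition. The points of $\hat h$ belong to every high model, so all demands which involve only these points hold.

*Demand (3).* For $x\in Z$, the maps $f_x,g_x$ link $(u_x,v_x)$ over every new model.

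*Demand (2).* Let $x\in Z$ and $N_0\trianglelefteq N_1$, where at least one of the two models is new.

If $N_0$ is low, then by (iv) the profiles of $x$ and $h(x)$ over $(N_0,N_1)$ are their profiles over $(N_0,N)$. These agree.

If $N_0$ is new, then $u_x$ and $v_x$ have the same profile over $(N_0,N_1)$, by 1.3. This settles (P1). It also settles (P2) and (P3) when $N_1$ is new. When $N_1$ is high, (iii) shows that (P2) and (P3) have the same truth values over $(N_0,N_1)$ as over $(N,N_1)$, for $x$ and for $h(x)$. So we use (2) for $q$.

*Demand (1) and preservation of order.* By (ii), equivalence over a new model agrees with $\sim_N$ on $\operatorname{dom}h$ and on $\operatorname{ran}h$. So it remains to compare $\hat w$ with $x$, and $\hat h(\hat w)$ with $h(x)$, for $w,x\in Z$.

Over a high model both pairs are inequivalent. Over a low model $N_0$, (iv) shows that $\hat w\sim_{N_0}x$ iff $w\sim_{N_0}x$ and $[x]_{N_0}$ meets $N$. The same holds for the images, and we use (1) and (2) for $q$. For the order and the new models there are three cases.

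*Case A: $w\not\sim_N x$.* A cut from $F$ separates $w$ from $x$, and $\hat w$ is on the same side of it as $w$. The same is true of the images. So order is preserved, and both pairs are inequivalent over all new models.

*Case B: $w\sim_N x$, and $x$ has no anchor over $M$.* Drop the subscripts from $u_x,v_x,f_x,g_x$. Over $\hat N$ we have
$$\hat w\sim\hat x\sim\hat u,\qquad x\sim u,\qquad \hat h(\hat w)\sim\hat v,\qquad h(x)\sim v.$$
Also $f(\hat u)=g(\hat v)$ and $f(u)=g(v)\notin\hat N$. By $(*)$, $\hat u\not\sim_{\hat N}u$. By 1.3(a), $f(\hat u)\not\sim_{\hat N}f(u)$, and hence $\hat v\not\sim_{\hat N}v$. Moreover, $\hat u<u$ iff $f(\hat u)<f(u)$ iff $\hat v<v$. Since classes are convex, order is preserved. Both pairs are inequivalent over all new models.

*Case C: $w\sim_N x$, and $x$ has an anchor over $M$.* Say $I$ and $I'$ are upper anchors of $x$ and $h(x)$ over $M$. Then $\hat w\in I\cap M$ and $\hat h(\hat w)\in I'\cap M$. So $\hat w<x$ and $\hat h(\hat w)<h(x)$.

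Let $N_1$ be high. Since $I$ is the anchor of $x$ over $\hat N_1$,
$$\hat w\sim_{\hat N_1}x\iff I\text{ is an anchor of }\hat w\text{ over }\hat N_1\iff I\text{ is an anchor of }w\text{ over }N_1.$$
The last statement is equivalent to (P2) for $w$ over $(N,N_1)$. Indeed, a witness to (P2) is an anchor over $N$, so it lies in $M$ by (iii), and therefore equals $I$. The same calculation applies to the images, and (2) for $q$ finishes the case.

This proves the claim and Theorem 2.3. ⊣

## Section 3: A covering theorem

From now on we assume PFA. References A.1–A.7 are to the appendix.

**3.1 Definition.** An order is *closed* if it has endpoints, every increasing $\omega_1$-sequence has a supremum, and every decreasing $\omega_1$-sequence has an infimum. The *closure* of $L$ is obtained by inserting one new point into each cut which is trivial, has cofinality $\omega_1$, or has a complement of coinitiality $\omega_1$.

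**3.2 Fact.** The closure of an order of size $\aleph_1$ is closed and has size $\aleph_1$.

**Proof**: An old point lies between any two new ones. So each strictly monotone $\omega_1$-sequence is interleaved with one from $L$, and converges to an inserted point.

For the size, let $L$ have universe $\omega_1$. The pairs $(\alpha,\{\beta<\alpha:\beta<_Lx\})$, for $\alpha<\omega_1$ and $x\in L$, form a tree of size $\aleph_1$ under end-extension. If $I$ has cofinality $\omega_1$, or its complement has coinitiality $\omega_1$, then the pairs $(\alpha,I\cap\alpha)$ form an uncountable branch. Apply A.4. ⊣

**3.3 Definitions.** Fix a Countryman line $C$ with universe $\omega_1$. Fix distinct $r_t\in\mathbb Z^\omega$ for $t<\omega_1$, and let $X$ be $\omega_1$ ordered by comparing the $r_t$ lexicographically. So $X$ is isomorphic to a set of reals. The *basic orders* are
$$\omega_1,\quad\omega_1^*,\quad C,\quad C^*,\quad X,\quad X^*.$$
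All have universe $\omega_1$. A *chart* on $L$ is a monotone map from $L$ to a basic order.

For the rest of this section $L$ is a closed order with universe $\omega_1$. The sign $<$ compares ordinals, while "above", "below" and "side", said of points of $L$, refer to $<_L$.

For $x\ge\beta$, let $K_\beta(x)$ be the convex set of those $x'\ge\beta$ which lie on the same side of every $\alpha<\beta$ as $x$ does. The cuts of a countable order embed into $\mathbb R$. So by A.2 we can fix charts $\pi_\beta:L\setminus\beta\to X$ whose fibres are exactly the sets $K_\beta(x)$.

Let $A_x$ be the set of limit ordinals $\gamma\le x$ such that, for every $\beta<\gamma$, the set $K_\beta(x)\cap\gamma$ has points on both sides of $x$. It is a closed set of ordinals.

**3.4 Lemma.** *Let $N$ contain $\langle\pi_\beta:\beta<\omega_1\rangle$, and let $\delta=\delta_N\le x$.*

(a) *If $\delta\notin A_x$, then $x$ has an anchor over $N$, or $\pi_\beta(x)\notin N$ for some $\beta<\delta$.*

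(b) *If $\delta\in A_x$, then $[x]_N=K_\delta(x)$ and $x$ has no anchor over $N$.*

**Proof**: (a) Say $K_\beta(x)\cap\delta$ has no point above $x$, where $\beta<\delta$. If $\pi_\beta(x)\in N$, then $K_\beta(x)\in N$, and its upper end is an upper anchor of $x$.

(b) Clearly $[x]_N\subseteq K_\delta(x)$. It suffices to show that no cut $I\in N$ touches $K_\delta(x)$. For such a cut, $I\cap\delta=\{\alpha<\delta:\alpha<_Lx\}$. As $L$ is closed, $I$ has countable cofinality or its complement has countable coinitiality. Say the first holds. Then $I\cap\beta$ is cofinal in $I$ for some $\beta<\delta$. So $K_\beta(x)\cap\delta$ has no point below $x$, contrary to $\delta\in A_x$. ⊣

**3.5 Theorem.** *There are charts $\langle f_\xi:\xi<\omega_1\rangle$ on $L$ and a club $E$ with the following property. For each $x\in L$, the intervals of ordinals*
$$(\xi,f_\xi(x)],\qquad x\in\operatorname{dom}f_\xi,$$
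*cover all of $E\cap(x+1)$ except for a finite set $D_x\subseteq A_x$.*

**Proof**: By A.6 take a club $E_0$ which measures all the sets $A_x$. For $\gamma\in E_0$ let $\gamma'$ be the next member of $E_0$. We use three kinds of charts.

The first kind are the maps $\pi_\beta$.

For the second kind, let $I$ be a cut of cofinality $\omega_1$, and fix an increasing cofinal sequence $s$ in it. Take the chart from $I$ to $\omega_1$ which sends $a$ to the least $\alpha$ with $a\le_Ls(\alpha)$. Take also the symmetric charts into $\omega_1^*$. As $L$ is closed, there are at most $\aleph_1$ charts of this kind.

For the third kind, let $\beta\in E_0$ and let $K$ be a fibre of $\pi_\beta$. Put
$$T(\beta,K)=\{K_\gamma(x):x\in K,\ \beta\le\gamma\in E_0,\ E_0\cap(\beta,\gamma']\subseteq A_x\}.$$
The least ordinal in such a set $K_\gamma(x)$ lies in $[\gamma,\gamma')$. So under reverse inclusion this is a tree with countable levels, indexed by members of $E_0\setminus\beta$.

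The tree has no uncountable branch. Along such a branch, each set would have points on both sides of the next set. The supremum of the chosen lower points would then lie in every set of the branch. But the set at level $\gamma$ is disjoint from $\gamma$.

By A.1 the tree is a union of countably many antichains. Such an antichain $S$ consists of disjoint convex sets, so $L$ orders it. This order is induced by a lexicographic ordering of the tree. Hence $S$ is countable or an Aronszajn line. By A.5 fix an embedding of $S$ into $\eta_C$. For $x\in\bigcup S$, let $j(x)$ be the image of the member of $S$ containing $x$.

For each finite sequence $\nu$ from $C^*+\{0\}+C$, take the two charts $x\mapsto j(x)(|\nu|)$. They are defined when $j(x)$ extends $\nu$ and this value lies in $C$, respectively in $C^*$.

List all these charts as $\langle f_\xi:\xi<\omega_1\rangle$. Let $E\subseteq E_0$ be a club of heights of models which contain this list and all the choices made. Let $N$ be such a model, of height $\gamma\le x$. If a listed chart belongs to $N$ and sends $x$ outside $N$, then $\gamma$ is covered. So by 3.4(a), the set $D_x$ of uncovered points is contained in $A_x$.

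Suppose $D_x$ is infinite, and let $\delta$ be the supremum of its first $\omega$ members. As $E_0$ measures $A_x$, there is $\beta\in E_0\cap\delta$ with $E_0\cap(\beta,\delta)\subseteq A_x$. Pick $\gamma\in D_x\cap(\beta,\delta)$, and $N$ as above of height $\gamma$.

The fibre $K=K_\beta(x)$ meets $\gamma$, so it belongs to $N$. Hence so do the countably many chosen antichains of $T(\beta,K)$, together with their embeddings. The set $K_\gamma(x)$ lies in one of these antichains. It is not in $N$, because it is nonempty and disjoint from $\gamma$. So the corresponding sequence $j(x)$ is not in $N$. Being eventually zero, it has a first term outside $N$. A chart of the third kind now covers $\gamma$, a contradiction. ⊣

## Section 4: The universal order

**4.1 Definition.** Let $W$ be a closed order of size $\aleph_1$. Then $U(W)$ is the set of sequences in $(W\times\mathbb Z)^\omega$ which are eventually equal to $(\min W,0)$, ordered lexicographically. A *cone* is the set of its members which extend a given finite sequence.

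**4.2 Lemma.** *$U(W)$ has size $\aleph_1$ and is self-similar and normal.*

**Proof**: The size is clear. Each cone is convex and isomorphic to $U(W)$, and a cone lies between any two points. So $U(W)$ is self-similar. Since $W$ has endpoints, each cone has cofinality and coinitiality $\omega$. This gives (N1) for trivial cuts.

Let $I$ be a nontrivial cut. The cones which it splits form a chain $O_0\supset O_1\supset\cdots$. Suppose the chain is infinite. Each $O_n$ has points on both sides of $O_{n+1}$, and $\bigcap_n O_n$ has at most one point. So (N1) holds at $I$.

Otherwise $I$ induces a nontrivial cut $Q$ of $W\times\mathbb Z$ on the immediate subcones of the last split cone. If $Q$ has countable cofinality, then $I$ has cofinality $\omega$. If not, then $Q=I_0\times\mathbb Z$, where $I_0$ has cofinality $\omega_1$. As $W$ is closed, $W\setminus I_0$ has a first point. So the complement of $I$ has coinitiality $\omega$.

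For (N2), let $W\in N$ and $y\notin N$. Let $y(n)=(w,m)$ be the first term outside $N$. By 1.3, $[y]_N$ is the union of the cones above $(y{\restriction}n)^\frown v$, for $v\in[w]_N\times\mathbb Z$. Suppose $y$ has no upper anchor. Then neither has $w$. If $[w]_N$ had cofinality $\omega_1$, a cut from $N$ would separate it from its supremum, and this cut would be an upper anchor. So $[w]_N$ has countable cofinality, and $[y]_N$ has cofinality $\omega$. The other side is symmetric. ⊣

**4.3 Definition.** Fix a ladder $c_\delta(0)<c_\delta(1)<\cdots$ to each countable limit ordinal $\delta$. For a basic order $B$, let $\Lambda_B$ consist of the sequences
$$\lambda^B(\delta,t)=\langle r_t(0),c_\delta(0),r_t(1),c_\delta(1),\dots\rangle\qquad(\delta<\omega_1\text{ limit},\ t<\omega_1).$$
Order them by first difference, comparing even places in $\mathbb Z$ and odd places in $B$. Let $W$ be the closure of the sum of the twelve orders $B$ and $\Lambda_B$. Finally, put
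$$U=U(W).$$

The closure here can be described in ZFC. A strictly increasing $\omega_1$-sequence in $\Lambda_B$ has a first coordinate which is not eventually constant. This forces $B=\omega_1$, and the sequence is then cofinal among the elements with a certain finite beginning. Decreasing sequences are symmetric. So points are inserted only at ends of summands and at ends of sets determined by finite sequences. In particular, $|U|=\aleph_1$ in ZFC.

Let $L$ be a closed order with universe $\omega_1$, and let $f_\xi$, $E$ and $D_x$ be as in 3.5. Let $E'$ be the set of limit points of $E$.

**4.4 Lemma.** *There is $z\in H(\omega_2)$ with the following property. For all $x\in L$ and $\delta\in E'\cap(x+1)$, there are countable ordinals $\beta<\delta\le\alpha$ and $w\in W$ such that, for each model $N$ containing $z$:*

(a) *$w\notin N$ iff $\delta_N\le\alpha$;*

(b) *if $\beta<\delta_N\le\alpha$, then $(x,w)$ is matched over $N$.*

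**Proof**: The parameter $z$ will code the objects of 3.3, 3.5 and 4.3, and the clubs and maps chosen below.

If $\xi<\delta\le f_\xi(x)$ for some $\xi$, take $\beta=\xi$ and $\alpha=f_\xi(x)$. Let $w$ be $f_\xi(x)$ in the appropriate basic summand of $W$. Then (a) is clear, and (b) follows from 1.5(a). The remaining pairs $(x,\delta)$ have $\delta\in D_x\cap E'$. Call them *exceptional*. There are at most $\aleph_1$ of them.

*Step 1: a ladder for each exceptional pair.* Fix $\beta_0<\delta$ above $D_x\cap\delta$. The intervals $(\xi,f_\xi(x)]$ with $\xi<\delta$ cover $E\cap(\beta_0,\delta)$. Their right endpoints are below $\delta$, since $\delta$ is not covered.

Cut $E\cap(\beta_0,\delta)$ into $\omega$ consecutive compact pieces. Cover each piece by finitely many of these intervals which meet it. Only finitely many of the resulting right endpoints lie below any given ordinal less than $\delta$.

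From this subfamily, repeatedly pick an interval containing the least point of $E\cap(\beta_0,\delta)$ beyond the intervals already picked. The right endpoints $a_n=f_{\xi_n}(x)$ form a ladder to $\delta$. Moreover, if $\gamma\in E\cap(\beta_0,\delta)$ and $n$ is least with $a_n\ge\gamma$, then $\xi_n<\gamma$.

For $\gamma<\delta$, write $a(\gamma)$ for the least $a_n\ge\gamma$ and $c(\gamma)$ for the least $c_\delta(m)\ge\gamma$.

*Step 2: passing to the fixed ladder.* Apply A.7 to all the ladders from Step 1 and all the $c_\delta$, obtaining a club $E_1$. For each exceptional pair and all large enough $\gamma\in E_1\cap\delta$, the ordinals $a(\gamma)$ and $c(\gamma)$ lie in the same block of $E_1$.

The relation "lying in the same block" is a disjoint union of one-to-one partial functions $g_k$, $k<\omega$, such that each $g_k$ is:

- increasing as a map from $\omega_1$ to $\omega_1$;
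- increasing as a map from $C$ to $C$;
- increasing or decreasing as a map from $X$ to $X$.

To see this, enumerate the pairs from each block in a sequence of length at most $\omega$. For each $m$, the $m$-th pairs form a strictly increasing function on $\omega_1$. Refine these functions by a partition of $C^2$ into countably many chains, and then by A.3.

Fix an exceptional pair. For $\gamma\in(\beta_0,\delta)$ let $a(\gamma)=a_n$, and let $B(\gamma)$ be the target of $f_{\xi_n}$. There is one modification: reverse $B(\gamma)$ if this target is $X$ or $X^*$ and $(a(\gamma),c(\gamma))$ belongs to some $g_k$ which is not increasing on $X$. Thus, whenever $(a(\gamma),c(\gamma))\in g_k$, the map $g_k\circ f_{\xi_n}$ is a chart into $B(\gamma)$ which sends $x$ to $c(\gamma)$.

The order $B(\gamma)$ depends only on $a(\gamma)$ and $c(\gamma)$. So each of the six sets $\{\gamma\in(\beta_0,\delta):B(\gamma)=B\}\cup\{\delta\}$ is closed. By A.6, take a club $E_2$ measuring these sets for all exceptional pairs.

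For each exceptional pair we now have a basic order $B$ and $\beta\in[\beta_0,\delta)$ such that:

$(**)$ For every $\gamma\in E\cap E_1\cap E_2\cap(\beta,\delta)$, there are $k<\omega$ and $\xi<\gamma$ such that $g_k\circ f_\xi$ is a chart into $B$ sending $x$ to $c(\gamma)$.

If the intersection of the three clubs is bounded in $\delta$, we simply choose $\beta$ to make this vacuous.

*Step 3: the element $w$.* Put $t=\pi_\delta(x)$, $w=\lambda^B(\delta,t)$ and $\alpha=\max\{\delta,t\}$. Then (a) holds, since $w$ and $(\delta,t)$ are definable from each other. By 1.5(b), it suffices to check (b) with $w$ regarded as a point of $\Lambda_B$. Let $z\in N$ and $\gamma=\delta_N\in(\beta,\alpha]$.

Suppose $\gamma<\delta$, and let $c(\gamma)=c_\delta(m)$. On the sequences extending $w{\restriction}(2m+1)$, the map $s\mapsto s(2m+1)$ is a chart into $B$. It belongs to $N$ and sends $w$ to $c(\gamma)\notin N$. By $(**)$, the pair $(x,w)$ is linked over $N$.

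Suppose $\gamma>\delta$. Then $t\notin N$. The chart $\pi_\delta$ and the increasing map $\lambda^B(\delta,t')\mapsto t'$ into $X$ both belong to $N$. They link $(x,w)$ over $N$.

Suppose $\gamma=\delta$. By the first case, $(x,w)$ is linked below $N$. It remains to compare profiles. As $\delta\in A_x$, Lemma 3.4(b) shows that $x$ has no anchor over $N$ and that $[x]_N=\pi_\delta^{-1}\{t\}$. Every finite initial segment of $w$ is in $N$, so $[w]_N=\{w\}$ in $\Lambda_B$. By 1.2(b), $w$ has no anchor either. So (P2) and (P3) fail for both points over every $(N,N')$. For both, (P1) fails when $N'=N$, and is equivalent to $t\in N'$ when $N\in N'$. ⊣

**4.5 Theorem** (PFA). *Every linear order of cardinality $\aleph_1$ embeds into $U$.*

**Proof**: By 3.2 we may assume that the order $L$ is closed and has universe $\omega_1$. By 2.3 and 4.2 it suffices to find a local embedding $\varphi:L\to U$.

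Fix $x\in L$. The intervals $(\beta,\alpha]$ given by 4.4 form an open cover of the compact set $E'\cap(x+1)$. Take a minimal finite subcover. None of its intervals contains another, so it can be listed as $(\beta_i,\alpha_i]$, $i<n$, with both endpoints increasing in $i$. Let $w_i$ be the corresponding elements of $W$, and put
$$\varphi(x)=\langle(w_0,1),\dots,(w_{n-1},1),(\min W,0),(\min W,0),\dots\rangle.$$

Let $z\in N$ and $x\notin N$. Then $\delta_N\in E'\cap(x+1)$. Let $i$ be least with $\delta_N\le\alpha_i$. Some interval with index at least $i$ contains $\delta_N$, so $\beta_i<\delta_N$. By 4.4, the points $w_0,\dots,w_{i-1}$ lie in $N$, and $(x,w_i)$ is matched over $N$.

On the cone above $\varphi(x){\restriction}i$, consider the map sending $s$ to the first coordinate of $s(i)$. It is monotone, belongs to $N$, and sends $\varphi(x)$ to $w_i$. By 1.5(b), $(x,\varphi(x))$ is matched over $N$. ⊣

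## Section 5: Uniqueness and generalizations

We continue to assume PFA.

**5.1 Theorem.** *Every normal order of cardinality $\aleph_1$ in which all nonempty open intervals are universal is isomorphic to $U$. Hence $U$ does not depend on the choices in 3.3 and 4.3. Every finite increasing partial map from $U$ to $U$ extends to an automorphism.*

**Proof**: By 4.2 and 4.5, $U$ is such an order. Any two such orders are self-similar and embed into each other, so 2.3 applies.

The open intervals $(a,b)$ of $U$, allowing $a=-\infty$ and $b=\infty$, inherit (N1) and (N2). So they are all isomorphic to $U$. This gives the last assertion. ⊣

**5.2 Theorem.** *Let $\mathfrak M$ be a transitive model of ZFC with $\omega_1^{\mathfrak M}=\omega_1$. Then $\mathfrak M$ contains a copy of $U$. Consequently, a dense order which is $\aleph_1$-saturated in $\mathfrak M$ embeds every order of cardinality $\aleph_1$ from $V$.*

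**Proof**: Choose $C$, the $r_t$ and the ladders in $\mathfrak M$. They keep their defining properties in $V$. By the description of the closure in 4.3, $\mathfrak M$ computes $W$ and $U$ correctly. In $\mathfrak M$ the order $U$ has size $\aleph_1$, so there it embeds into every $\aleph_1$-saturated dense order. ⊣

For example, let $A\subseteq\omega_1$ be such that $\omega_1^{L[A]}=\omega_1$. Then $L[A]$ satisfies CH. Its saturated order of size $\aleph_1$ is not saturated in $V$, but it is still universal.

The Main Theorem is now proved. The same arguments give two more results.

**5.3 Conclusions.**

1. *The orders of cardinality $\aleph_1$ which contain neither $\omega_1$ nor $\omega_1^*$ have a universal member.*
2. *Let $U'$ be normal and self-similar. If $L$ is a union of countably many suborders each of which embeds into $U'$, then $L$ embeds into $U'$.*

**Proof**: (1) For such an order, taking the closure only adds endpoints, and 3.5 uses no charts of the second kind. So the proof of 4.5 works when $W$ is built from $C,C^*,X,X^*$ alone. The resulting $U(W)$ has no strictly monotone $\omega_1$-sequence, by the argument about the first nonconstant coordinate in 4.3.

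(2) Make the suborders disjoint, and let $\varphi$ be the union of their embeddings. Then $(x,\varphi(x))$ is linked over every model which contains these embeddings and omits $x$. Apply 1.5(a) and 2.3. ⊣

## Appendix

**Aronszajn lines**

An *Aronszajn line* is an uncountable order which contains no copy of $\omega_1$, of $\omega_1^*$, or of an uncountable set of reals. Every lexicographic ordering of an Aronszajn tree is an Aronszajn line [T84].

A *Countryman line* is an uncountable order $C$ such that $C^2$, ordered coordinatewise, is a union of countably many chains. Such lines exist in ZFC [Sh 50], and they are Aronszajn. The order $\eta_C$ consists of the eventually zero $\omega$-sequences from $C^*+\{0\}+C$, ordered lexicographically. It is dense, so it embeds every countable order.

**Quoted consequences of PFA**

**A.1** Martin's Axiom for $\aleph_1$ dense sets holds. Hence any $\aleph_1$ members of $\omega^\omega$ are eventually dominated by a single function, and every Aronszajn tree is a union of countably many antichains [BMR].

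**A.2** ([B73], [B84]) Every set of at most $\aleph_1$ reals order-embeds into every uncountable set of reals.

**A.3** ([ARS]) Every one-to-one function from a set of at most $\aleph_1$ reals into $\mathbb R$ is a union of countably many increasing or decreasing functions. This is the open colouring axiom of [ARS], a consequence of PFA, applied to the graph of the function.

**A.4** ([B84]) A tree of height $\omega_1$ and cardinality $\aleph_1$ has at most $\aleph_1$ uncountable branches.

**A.5** ([M09]) If $C$ is a Countryman line, then every Aronszajn line embeds into $\eta_C$.

**A.6** (Strong Measuring, [AK]) For every family of at most $\aleph_1$ closed bounded subsets of $\omega_1$, there is a club $E$ which *measures* each member $A$. This means that, for every limit point $\delta$ of $E$, some nonempty final segment of $E\cap\delta$ is contained in $A$ or disjoint from $A$.

**Aligning ladders**

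Two ordinals $\alpha,\alpha'$ lie in the same *block* of a closed set $E$ if $E\cap(\alpha+1)=E\cap(\alpha'+1)$. The forcing below is a variant of the usual one for destroying weak club guessing.

**A.7 Lemma** (PFA). *Let $\mathcal A$ be a family of at most $\aleph_1$ ladders. There is a club $E$ with the following property. Whenever $a,c\in\mathcal A$ are ladders to the same $\delta$, there is $\beta<\delta$ such that $\min(a\setminus\gamma)$ and $\min(c\setminus\gamma)$ lie in the same block of $E$ for all $\gamma\in E\cap(\beta,\delta)$.*

**Proof**: Force with the nonempty closed bounded sets $p\subseteq\omega_1$ which meet the requirement at all $\delta\le\max p$, ordered by end-extension. Any larger ordinal can be added to a condition. So it suffices to prove properness.

Let $\theta$ be large. Let $N^*$ be a countable elementary submodel of a larger $H(\theta')$, containing the forcing, $H(\theta)$ and a condition $p$. Let $\delta=N^*\cap\omega_1$, and list the dense sets in $N^*$ as $D_n$, $n<\omega$. Choose an $\in$-chain of countable $M_n\prec H(\theta)$, each in $N^*$, whose heights $\gamma_n$ converge to $\delta$. Require that $M_n$ contain the forcing, $p$ and $D_0,\dots,D_n$.

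By A.1 we may pass to a subsequence so that each ladder $a\in\mathcal A$ to $\delta$ meets $[\gamma_n,\gamma_{n+1})$ for almost all $n$. By A.1 again, choose $\beta_n<\gamma_n$ so that each such $a$ has $a\cap\gamma_n\subseteq\beta_n$ for almost all $n$. We may take $\beta_0>\max p$ and $\beta_{n+1}\ge\gamma_n$.

Put $p_{-1}=p$, and choose $p_n\in D_n\cap M_n$ extending $p_{n-1}\cup\{\beta_n\}$. Let $q=\bigcup_np_n\cup\{\delta\}$. The new points of $q$ below $\delta$ lie in the intervals $[\beta_n,\gamma_n)$.

Let $a,c\in\mathcal A$ be ladders to $\delta$. For large $n$ and $\gamma\in[\beta_n,\gamma_n)$, both $\min(a\setminus\gamma)$ and $\min(c\setminus\gamma)$ lie in $[\gamma_n,\beta_{n+1})$, which is disjoint from $q$. So $q$ is a condition, and it is $N^*$-generic. ⊣
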